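\documentclass[11pt]{amsart}
\usepackage[top=1.2in, bottom=1in, left=1in, right=1in]{geometry}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage[colorlinks=true,citecolor=magenta,linkcolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\DD}{\mathbb D}
\newcommand{\cO}{\mathcal O}
\newcommand{\CL}{\mathrm{CL}}
\newcommand{\step}[1]{\par\vspace{5pt}\hspace{15pt}\textit{Step #1.}}

\begin{document}

\title[C\oe ur\'e--Loeb bundles and the open immersion problem]{C\oe ur\'e--Loeb bundles and smooth counterexamples to the open immersion problem}
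\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The open immersion problem asks whether a complex space whose holomorphic functions separate points and give local coordinates must be an open subset of a Stein space. Preda showed that the C\oe ur\'e--Loeb bundle over $\C^*$ is such an open subset. We decide the question for all pull-backs of this bundle to open Riemann surfaces: a pull-back is open in a Stein space if and only if it is itself Stein or the infinite cyclic covering of its base is planar. In particular, a double covering of the C\oe ur\'e--Loeb bundle, branched along one fiber, is a smooth counterexample to the open immersion problem. We also construct, for every $n\geq 2$, a counterexample which is a bounded complex submanifold of $\C^{n+1}$ diffeomorphic to $\R^{2n}$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

On an open subset of a Stein space, the global holomorphic functions separate points and give local coordinates. The open immersion problem asks for the converse. Col\c toiu and Joi\c ta \cite{CJ} disproved it by means of locally reducible spaces. For manifolds, and even for normal spaces, it has remained open; see \cite{Preda} and \cite[Section 1]{KO}.

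One candidate for a smooth counterexample was the non-Stein bundle $E_{\CL}\to\C^*$ of C\oe ur\'e and Loeb \cite{CL}, whose fiber is a bounded domain of holomorphy in $\C^2$. Preda \cite{Preda} ruled it out. He proved that a principal $(\C,+)$-bundle over a punctured normal Stein surface is open in a Stein space whenever it extends over a modification, and applied this to Zaffran's description \cite{Z01} of $E_{\CL}$. Kusakabe and Ohsawa \cite{KO} then showed that the ambient space can be taken to be a normal threefold with one singular point. They also proposed a further candidate, whose status they left undecided.

In this article we solve the smooth open immersion problem in the negative, in two independent ways.

First, we determine exactly how far Preda's theorem extends when the base is changed. Let $B$ be a connected open Riemann surface and let $g\colon B\to\C^*$ be holomorphic and not null-homotopic. Holomorphic functions on the pull-back $g^*E_{\CL}$ always separate points and give local coordinates. We prove that \emph{$g^*E_{\CL}$ is an open subset of a Stein space if and only if it is Stein or the infinite cyclic covering of $B$ defined by $g$ is planar} (Theorem \ref{thm:main}). We also characterize the Stein case by harmonic functions on this covering (Proposition \ref{prop:stein}). Preda's result on $E_{\CL}$ is the case where the covering is $\C\to\C^*$. For $B=\C\setminus\{\pm1\}$ and $g(b)=b^2-1$, we obtain a threefold which is open in no Stein space, although it is a locally trivial bundle with Stein base and with a bounded Stein domain as fiber.

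Second, we reach the smallest possible dimension. \emph{For every $n\geq2$ there is a bounded, locally closed complex submanifold of $\C^{n+1}$, diffeomorphic to $\R^{2n}$, which admits no locally biholomorphic map to a Stein space} (Theorem \ref{thm:surface}). Neither the dimension nor the codimension can be lowered: open Riemann surfaces are Stein, and submanifolds of codimension zero are open subsets of $\C^n$.

\medskip

Section \ref{sec:prelim} fixes the notation and recalls the classical results that we use. Section \ref{sec:main} treats the bundles first and the hypersurfaces afterwards, and closes with a remark comparing the two obstructions.

\section{Preliminaries}\label{sec:prelim}

Complex spaces are reduced, Hausdorff and second countable, and $\DD$ is the unit disc. We write $K_M$ for the canonical bundle of a complex manifold $M$. A Riemann surface is \emph{planar} if any two closed curves on it have intersection number zero. By Koebe's theorem, this means that it embeds in $\mathbb P^1$. Besides the standard theory of coherent sheaves and Stein spaces, we use the following results.

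\begin{enumerate}[(F1)]
\item A Stein space of finite dimension admits a proper injective holomorphic map to some $\C^N$ which is an immersion at every regular point \cite{Nar}.
\item Every open Riemann surface admits a holomorphic immersion into $\C$ \cite{GN}.
\item Every domain in $\mathbb P^1$ is biholomorphic to a domain all of whose holomorphic automorphisms are M\"obius transformations \cite{Maskit}.
\item If a complex manifold is the increasing union of a sequence of Stein open subsets, each Runge in the next, then it is Stein \cite{Stein}.
\item If every compact subset of a smooth manifold lies in an open subset diffeomorphic to $\R^k$, then the manifold is diffeomorphic to $\R^k$ (Brown and Stallings; see \cite{Milnor}).
\end{enumerate}

\subsection{C\oe ur\'e--Loeb bundles}\label{ss:bundles}

Let $A=(a_{ij})\in SL_2(\Z)$ have trace greater than $2$. Its eigenvalues $\lambda>1$ and $\lambda^{-1}$ are irrational. Choose real eigenvectors $e_\pm$ with $Ae_\pm=\lambda^{\pm1}e_\pm$, and put
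\[
C=\{x_+e_++x_-e_-\mid x_+,x_->0\},\qquad C^\vee=\{m\in\Z^2\mid \langle m,e_+\rangle>0,\ \langle m,e_-\rangle>0\}.
\]
Note that $\langle m,e_\pm\rangle\neq0$ for every $m\in\Z^2\setminus\{0\}$. For $u\in(\C^*)^2$, let
\[
\ell(u)=(-\log|u_1|,-\log|u_2|),\qquad \phi(u)=(u_1^{a_{11}}u_2^{a_{12}},\,u_1^{a_{21}}u_2^{a_{22}}),
\]
so that $\ell\circ\phi=A\ell$. The Reinhardt domain $D=\ell^{-1}(C)$ is pseudoconvex and $\phi$-invariant, and it becomes bounded after a monomial change of coordinates. We regard $x_\pm$ as positive pluriharmonic functions on $D$. They satisfy $x_\pm\circ\phi=\lambda^{\pm1}x_\pm$.

Let $B$ be a connected open Riemann surface, and let $S\to B$ be a connected infinite cyclic covering with deck group generated by $\gamma$. The associated \emph{C\oe ur\'e--Loeb bundle} is
\[
E=E(A,S)=(D\times S)/\Z\longrightarrow B,
\]
where the generator acts by $(u,s)\mapsto(\phi(u),\gamma s)$. For $S=\C$ and $\gamma z=z+1$ we obtain a bundle $E_A\to\C^*$. The original example $E_{\CL}$ is $E_A$ for $A=\bigl(\begin{smallmatrix}1&1\\1&2\end{smallmatrix}\bigr)$.

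These bundles are the same as the nontrivial pull-backs of the bundles $E_A$. Indeed, let $g\colon B\to\C^*$ be holomorphic with $g_*\pi_1(B)=k\Z$. If $k=0$, then $g^*E_A\cong D\times B$ is Stein. If $k\geq1$, then $g^*E_A=E(A^k,S)$, where $S$ is a component of $\{(b,z)\mid g(b)=e^{2\pi iz}\}$ and $\gamma(b,z)=(b,z+k)$. Conversely, $\cO^*(B)\to H^1(B,\Z)$ is onto, so every $E(A,S)$ is of the form $g^*E_A$. In particular, it is a closed submanifold of $B\times E_A$.

A function $f\in\cO(E)$ lifts to $D\times S$, where it has a normally convergent Laurent expansion. The invariance of $f$ gives a relation between the coefficients:
\begin{equation}\label{eq:laurent}
f(u,s)=\sum_{m\in\Z^2}f_m(s)u^m,\qquad f_m\in\cO(S),\qquad f_m\circ\gamma=f_{A^Tm}.
\end{equation}

Using (F2), we fix a holomorphic immersion $\zeta\colon B\to\C$. It serves as a local coordinate on $B$ and on $S$.

\subsection{The cusp model and its charts}\label{ss:cusp}

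We recall the following from \cite[Section 2]{Hirz}; see also \cite{Z01} and \cite[Section 2.2]{Preda}. Adding an infinite chain of rational curves to $D$ gives a complex surface $\widehat D$ on which $\phi$ generates a free and properly discontinuous action. The surface $\widetilde Y=\widehat D/\Z$ is the union of $D/\Z$ and a compact cycle of rational curves. Contracting the cycle gives a modification $\rho\colon\widetilde Y\to Y$ onto a normal surface with a cusp $a$, and $Y\setminus\{a\}=D/\Z$. The surface $Y$ is Stein, because $1/(x_+x_-)$ extends to a continuous exhaustion of $\widetilde Y$ which vanishes on the cycle and is strictly plurisubharmonic off it.

We shall also use charts attached to arbitrary rational directions in $C$. Let $\nu\in C\cap\Z^2$ be primitive, and complete it to a basis $\nu,\nu'$ of $\Z^2$. Define coordinates $(\xi,\eta)$ on $(\C^*)^2$ by
\[
u^m=\xi^{\langle m,\nu\rangle}\eta^{\langle m,\nu'\rangle}\qquad(m\in\Z^2).
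\]
Then $\ell=-\log|\xi|\,\nu-\log|\eta|\,\nu'$. Choose an open convex cone $C_\nu\subset C$ containing $\nu$ and so narrow that $A^nC_\nu\cap C_\nu=\emptyset$ for $n\neq0$. The set
\[
U_\nu=\ell^{-1}(C_\nu)\cup\{\xi=0\}
\]
is open in $\C\times\C^*$, and the quotient map $(U_\nu\setminus\{\xi=0\})\times S\to E$ is injective. Suppose that $f\in\cO(E)$ has $f_m=0$ for all $m\notin C^\vee\cup\{0\}$. Then no negative power of $\xi$ occurs in \eqref{eq:laurent}. Hence $f$ extends holomorphically to $U_\nu\times S$, and
\begin{equation}\label{eq:boundary}
f(0,\eta,s)=f_0(s).
\end{equation}

\subsection{Green functions on the covering}\label{ss:green}

Fix a closed coordinate disc $K\subset S$, with center $s_0$, which is disjoint from its other translates. If $S$ has a Green function $G$, put $G_n=G(\gamma^ns_0,s_0)$ for $n\neq0$. Since $G$ is symmetric and $\gamma$-invariant, $G_{-n}=G_n$. By Harnack's inequality, for every compact $Q\subset S$ there is $c>0$ such that
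\begin{equation}\label{eq:harnack}
c^{-1}G_n\leq G(\gamma^ns,s')\leq c\,G_n\qquad(s,s'\in Q,\ |n|\text{ large}).
\end{equation}

For a smoothly bounded domain $\Omega\Subset S$ containing $\gamma^nK$, let $\omega_{n,\Omega}$ be the continuous function on $\overline\Omega$ which is $1$ on $\gamma^nK$, is $0$ on $\partial\Omega$, and is harmonic elsewhere. As $\Omega$ exhausts $S$, these functions increase locally uniformly to a function $\omega_n$. If $S$ has no Green function, then $\omega_n\equiv1$. Otherwise, the maximum principle, applied to the Green functions of the domains $\Omega$, gives
\begin{equation}\label{eq:measure}
\omega_n\geq G(\cdot,\gamma^ns_0)\big/\max_{\partial K}G(\cdot,s_0)\qquad\text{on }S\setminus\gamma^nK.
\end{equation}

\section{The main results}\label{sec:main}

We begin with the construction of ambient Stein spaces. The next theorem contains \cite[Theorem 3.1]{Preda}, which is the case of a normal surface, a single point, and the group of translations of $\C$. As there, the essential input is Grauert's direct image theorem. We shall need the full affine group.

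\begin{theorem}\label{thm:affine}
Let $Y$ be a Stein space, let $Z\subset Y$ be a closed analytic subset, and let $\rho\colon\widetilde Y\to Y$ be a proper holomorphic map which is biholomorphic over $Y^*=Y\setminus Z$. Let $P\to\widetilde Y$ be a holomorphic bundle with fiber $\C^r$ and with the affine group as structure group. Then there are a Stein space $X$ and a holomorphic map $\pi\colon X\to Y$ such that $P|_{\rho^{-1}(Y^*)}\cong X\setminus\pi^{-1}(Z)$.
\end{theorem}

\begin{proof}
The holomorphic functions on $P$ which are affine on each fiber form a locally free sheaf $\mathcal F$ of rank $r+1$ on $\widetilde Y$. The sheaf $\mathcal G=\rho_*\mathcal F$ is coherent. Let $L\to Y$ be the reduction of the linear space associated with $\mathcal G$ \cite[Chapter 1]{Fischer}. Its fiber over $y$ is the dual of $\mathcal G_y/\mathfrak m_y\mathcal G_y$, and sections of $\mathcal G$ define holomorphic functions on $L$. If $N$ sections generate $\mathcal G$ over an open set $U$, they embed $L|_U$ as a closed subspace of $U\times\C^N$.

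By Cartan's theorem A, finitely many global sections generate $\mathcal G$ over any given $U\Subset Y$. Hence $L$ is holomorphically separable. The holomorphic hull of a compact subset of $L$ is closed, lies over a compact subset of $Y$, and each of these sections is bounded on it. The hull is therefore compact, and $L$ is Stein.

The constant function $1$ on $P$ is a section of $\mathcal G$, and so defines a function $e\in\cO(L)$. The closed analytic subset $X=\{e=1\}$ of $L$ is Stein. Over $Y^*$, the space $L$ is the vector bundle dual to $\mathcal F$, and evaluation at points of $P$ identifies $P$ with its affine subbundle $\{e=1\}$.
\end{proof}

\vspace{10pt}

Next we determine when $E(A,S)$ is Stein, and what its holomorphic functions look like when it is not. The study of the decay of Laurent coefficients along orbits goes back to C\oe ur\'e and Loeb \cite{CL}, and was developed in \cite{Z01,OZ,Z08}. When $B$ is an annulus, condition (d) below amounts to Zaffran's sharp bound on the modulus \cite{Z08}.

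\begin{proposition}\label{prop:stein}
For $E=E(A,S)$, the following are equivalent:
\begin{enumerate}[\rm(a)]
\item $E$ is Stein;
\item there are $f\in\cO(E)$ and $m\notin C^\vee\cup\{0\}$ with $f_m\not\equiv0$;
\item $S$ has a Green function, and $\limsup_{n\to\infty}G_n^{1/n}\leq\lambda^{-1}$;
\item there is a positive harmonic function $h$ on $S$ with $h\circ\gamma=\lambda h$.
\end{enumerate}
\end{proposition}

\begin{proof}
We divide the proof into four steps.

\step{1} We prove that (a) implies (b). If (b) fails, fix $s\in S$ and $x\in C$. On the set $\ell^{-1}(x+\overline C)\times\{s\}$, every $f\in\cO(E)$ is bounded by $\sum_m|f_m(s)|e^{-\langle m,x\rangle}<\infty$. This set is closed and noncompact in a fiber of $E$, so $E$ is not Stein.

\step{2} We prove that (b) implies (c). Put $m_\pm=\langle m,e_\pm\rangle$. One of these numbers is negative. Replacing $(A,\gamma)$ by $(A^{-1},\gamma^{-1})$ changes neither $E$ nor (c), so we may assume $m_+<0$. Let $v=\log|f_m|$. By \eqref{eq:laurent} and Cauchy's estimate on the torus $\ell^{-1}(e_++e_-)$, for each compact $Q\subset S$ there is a constant $c_Q$ with
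\begin{equation}\label{eq:decay}
\sup_Q v\circ\gamma^n\leq c_Q+\lambda^nm_++\lambda^{-n}m_-\leq\tfrac12m_+\lambda^n\qquad\text{for all large }n.
\end{equation}

Suppose that (c) fails. If $S$ has no Green function, then $\omega_k\equiv1$ for all $k$. Otherwise, there is $\mu<\lambda$ with $G_k>\mu^{-k}$ for infinitely many $k\geq1$, and \eqref{eq:harnack} and \eqref{eq:measure} apply. In both cases we find $k\geq1$ with $\min_K\omega_k>\lambda^{-k}$. Choose $\Omega\supset K\cup\gamma^kK$ so large that
\[
\theta:=\min_K\omega_{k,\Omega}>\lambda^{-k}.
\]
Put $b_n=\sup_Kv\circ\gamma^n$, which is finite since $f_m\not\equiv0$. For large $n$, the subharmonic function $v\circ\gamma^n$ is negative on $\overline\Omega$ by \eqref{eq:decay}, and it is at most $b_{n+k}<0$ on $\gamma^kK$. Hence $v\circ\gamma^n\leq b_{n+k}\,\omega_{k,\Omega}$ on $\Omega$, and so $b_n\leq\theta b_{n+k}$. Iterating, we get
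\[
b_n\leq\theta^jb_{n+jk}\leq\tfrac12m_+\lambda^n(\theta\lambda^k)^j\longrightarrow-\infty\qquad(j\to\infty),
\]
a contradiction.

\step{3} We prove that (c) and (d) are equivalent. Assume (c), and let $1<\mu<\lambda$ and $s_1\in S$. By \eqref{eq:harnack} and the symmetry $G_{-n}=G_n$, the two series
\[
\sum_{n\in\Z}\mu^{\mp n}G(\gamma^ns,s_1)
\]
converge to positive harmonic functions of $s$ off the orbit of $s_1$. Composition with $\gamma$ multiplies them by $\mu^{\pm1}$. Normalize them to equal $1$ at $s_0$, let $\mu\to\lambda$, and let the image of $s_1$ leave every compact subset of $B$. By Harnack's theorem, a subsequence yields positive harmonic functions $h_\pm$ on $S$ with
\begin{equation}\label{eq:hpm}
h_\pm\circ\gamma=\lambda^{\pm1}h_\pm.
\end{equation}
This proves (d).

Conversely, a function $h$ as in (d) is positive, harmonic and nonconstant, so $S$ has a Green function. The maximum principle gives $h\geq\lambda^n(\min_Kh)\,\omega_n$. Evaluating at $s_0$ and using \eqref{eq:measure}, we get $G_n=O(\lambda^{-n})$.

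\step{4} We prove that (c) implies (a). Let $h_\pm$ be as in \eqref{eq:hpm}. Let $r$ be a smooth strictly subharmonic exhaustion of $B$, and fix a sublevel set $B_t=\{r<t\}$. Derivatives on $S$ are taken with respect to $\zeta$.

The derivatives of $\log h_\pm$ are $\gamma$-invariant, hence bounded over $\overline B_t$. For $\psi=e^{k\operatorname{Re}\zeta}$ with $k$ large, we therefore have
\[
\Delta(h_\pm\psi)=h_\pm\psi\Bigl(k^2+2k\,\frac{\partial\log h_\pm}{\partial\operatorname{Re}\zeta}\Bigr)>0\qquad\text{over }\overline B_t.
\]
For small $\varepsilon>0$, the functions $H_\pm=h_\pm(1-\varepsilon\psi)$ are thus positive and strictly superharmonic over $\overline B_t$, and they still satisfy \eqref{eq:hpm}. By invariance and compactness, there is $p>1$ such that $H=H_\pm$ satisfies
\begin{equation}\label{eq:strict}
-(p-1)\,H_{\zeta\bar\zeta}/H\geq|H_\zeta/H|^2\qquad\text{over }\overline B_t.
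\end{equation}

We claim that $(x/H)^p$ is plurisubharmonic for $(x,H)=(x_\pm,H_\pm)$. Let $\alpha$, $\beta$ and $q$ be the values of $\partial x/x$, of $\partial H/H$ and of the Levi form of $H$ divided by $-H$ on a given tangent vector. The Levi form of $(x/H)^p$ on this vector is $p(x/H)^p$ times
\[
q+|\beta|^2-|\alpha|^2+p|\alpha-\beta|^2
=q-2\operatorname{Re}\bigl(\bar\beta(\alpha-\beta)\bigr)+(p-1)|\alpha-\beta|^2
\geq q-\frac{|\beta|^2}{p-1}.
\]
This is nonnegative by \eqref{eq:strict}, which proves the claim. The invariant function
\[
\Bigl(\frac{x_+}{H_+}\Bigr)^p+\Bigl(\frac{x_-}{H_-}\Bigr)^p+\frac1{x_+x_-}+\frac1{t-r}
\]
is therefore strictly plurisubharmonic on $E|_{B_t}$. Indeed, the third term is strictly plurisubharmonic on $D$, and the fourth is strictly subharmonic on $B_t$.

This function is also an exhaustion. A sublevel set lies over a compact subset of $B_t$, so its points have representatives $(u,s)$ with $s$ in a fixed compact set. For these, $x_+$ and $x_-$ are bounded above and $x_+x_-$ is bounded away from zero, so $u$ lies in a compact subset of $D$.

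Thus $E|_{B_t}$ is Stein. For $t<t'$, it is a sublevel set of a plurisubharmonic function on $E|_{B_{t'}}$, and hence is Runge there. By (F4), $E$ is Stein.
\end{proof}

\vspace{10pt}

Our obstruction comes from the following lemma. Its proof is Zariski's classical argument for reaching a divisor by successive blow-ups; compare \cite[Lemma 2.45]{KM}.

\begin{lemma}\label{lem:curve}
Let $W$ be a connected complex manifold of dimension $2$, and let $\Gamma\subset W$ be a closed connected smooth complex curve. Let $\psi\colon W\to\Sigma$ be a holomorphic map to a complex space of dimension at most $2$ which is injective on $W\setminus\Gamma$. Then there is a closed discrete set $\Theta\subset W$ such that:
\begin{enumerate}[\rm(i)]
\item all but countably many fibers of $\psi|_{\Gamma\setminus\Theta}$ are finite;
\item if $\psi|_\Gamma$ is constant, then $\Gamma\setminus\Theta$ is biholomorphic to an open subset of a compact Riemann surface.
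\end{enumerate}
\end{lemma}

\begin{proof}
The map $\psi$ has generic rank $2$. We may therefore assume that $\Sigma$ is irreducible of dimension $2$, and then $\psi(W)\not\subset\Sigma_{\rm sing}$. Let $\sigma\colon\widetilde\Sigma\to\Sigma$ be a resolution of singularities. It is proper, and its fibers are finite except over a discrete set. The map $\widetilde\psi=\sigma^{-1}\circ\psi$ is meromorphic on $W$, hence holomorphic outside a closed discrete set $\Theta$. It is injective on $W\setminus(\Gamma\cup\Theta)$.

If $\widetilde\psi(\Gamma\setminus\Theta)$ is a point, we blow up this point and change $\sigma$, $\widetilde\psi$ and $\Theta$ accordingly. The new map sends $\Gamma\setminus\Theta$ into the exceptional curve, where the Jacobian of the blow-up vanishes. By the chain rule, the order of vanishing along $\Gamma$ of the Jacobian of $\widetilde\psi$ has strictly decreased. After finitely many steps, $\widetilde\psi$ is therefore nonconstant on $\Gamma\setminus\Theta$.

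Now $\widetilde\psi\colon W\setminus\Theta\to\widetilde\Sigma$ has discrete fibers, so it is open. It is also injective. Otherwise, two disjoint open sets would have images with a nonempty open intersection. A point of this intersection outside the null set $\widetilde\psi(\Gamma\setminus\Theta)$ would then have two preimages outside $\Gamma$.

Thus the fiber of $\psi|_{\Gamma\setminus\Theta}$ over $y$ injects into $\sigma^{-1}(y)$, which proves (i). If $\psi(\Gamma)=\{y\}$, then $\Gamma\setminus\Theta$ maps injectively into an irreducible component of the compact curve $\sigma^{-1}(y)$. This map lifts to the normalization of the component, which proves (ii).
\end{proof}

We can now prove the classification. The idea is that an ambient Stein space contains the critical locus of a projection to $\C^3$ as an analytic surface. This surface can be followed into the cusp, where it contains a finite branched covering of $S$.

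\begin{theorem}\label{thm:main}
Let $E=E(A,S)$ be a C\oe ur\'e--Loeb bundle over a connected open Riemann surface. Holomorphic functions on $E$ separate points and give local coordinates. Moreover, $E$ is biholomorphic to an open subset of a Stein space if and only if at least one of the following holds:
\begin{enumerate}[\rm(1)]
\item $S$ carries a positive harmonic function $h$ with $h\circ\gamma=\lambda h$, that is, $E$ is Stein;
\item $S$ is planar.
\end{enumerate}
\end{theorem}

\begin{proof}
The first step gives the positive statements. The other four give the converse.

\step{1} We show that (2) is sufficient. By (F3), we may assume that $S\subset\mathbb P^1$ and that $\gamma$ is a M\"obius transformation. It has a fixed point, which is not in $S$. Placing this point at infinity, we get $S\subset\C$ with $\gamma$ affine. In the notation of Section \ref{ss:cusp},
\[
P=(\widehat D\times\C)/\Z\longrightarrow\widetilde Y
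\]
is a bundle of affine lines, and $E$ is an open subset of its restriction to $D/\Z=Y\setminus\{a\}$. By Theorem \ref{thm:affine}, $E$ is open in a Stein space.

In particular, this applies to $E_A$. An arbitrary $E(A,S)$ is a closed submanifold of $B\times E_A$, so the first assertion of the theorem follows.

\step{2} From now on, we assume that $E$ is not Stein and is an open subset of a Stein space $X$. We must prove that $S$ is planar. In this step we extend the inclusion to the charts $U_\nu\times S$.

Replacing $X$ by the irreducible component containing $E$, and then by its image under the map in (F1), we may assume that $X$ is a closed irreducible analytic subset of $\C^N$ of dimension $3$. Let
\[
\Phi=(\Phi_1,\dots,\Phi_N)\colon D\times S\to X
\]
be the lift of the inclusion. By Proposition \ref{prop:stein}, every $f\in\cO(E)$ has $f_m=0$ for $m\notin C^\vee\cup\{0\}$. Since $X$ is closed, $\Phi$ extends to a holomorphic map $U_\nu\times S\to X$ for every primitive $\nu\in C\cap\Z^2$. The extension is injective on $\{\xi\neq0\}$. By \eqref{eq:boundary} and \eqref{eq:laurent},
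\begin{equation}\label{eq:beta}
\Phi(0,\eta,s)=\beta(s),\qquad \beta\circ\gamma=\beta,
\end{equation}
where $\beta\colon S\to X$ is formed by the coefficients of index $0$ of $\Phi_1,\dots,\Phi_N$.

\step{3} We find an analytic surface in $X$ which reaches the cusp. As $\det A=1$, the nowhere vanishing form $\frac{du_1}{u_1}\wedge\frac{du_2}{u_2}\wedge d\zeta$ descends to $E$. After renumbering the coordinates $z_1,\dots,z_N$ of $\C^N$, we have
\[
d\Phi_1\wedge d\Phi_2\wedge d\Phi_3=J\,\frac{du_1}{u_1}\wedge\frac{du_2}{u_2}\wedge d\zeta
\]
with $J\in\cO(E)$ and $J\not\equiv0$. Let $\Sigma\subset X$ be the support of the coherent sheaf $\Omega^1_X/\sum_{i=1}^3\cO_X\,dz_i$. It is a closed analytic subset of $X$ with $\Sigma\cap E=\{J=0\}$. Hence $\dim\Sigma\leq2$.

In a chart $U_\nu\times S$, the left side above is holomorphic, while the right side equals $\pm J\,d\xi\wedge d\eta\wedge d\zeta/(\xi\eta)$. So $J$ vanishes on $\{\xi=0\}$, that is, $J_0=0$. The set
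\[
\mathcal N=\{m\in\Z^2\mid J_m\not\equiv0\}
\]
is thus a nonempty subset of $C^\vee$, and it is $A^T$-invariant by \eqref{eq:laurent}.

For $x$ in a compact subset of $C$, we have $\langle m,x\rangle\geq c|m|$ on $C^\vee$ for some $c>0$. Hence $\min_{m\in\mathcal N}\langle m,x\rangle$ is attained, and locally in $x$ only finitely many $m$ compete. Suppose that the minimizer were unique for every $x\in C$. Then it would be locally constant, hence a constant $m$. Comparing $x$ with $Ax$ would give $A^Tm=m$, which is impossible.

So there is $x\in C$ with two distinct minimizers $m,m'$. As $\langle m-m',x\rangle=0$, the vector $x$ is a positive multiple of a primitive vector $\nu\in C\cap\Z^2$. We fix this $\nu$, and put $\tau=\min_{m\in\mathcal N}\langle m,\nu\rangle$. On $U_\nu\times S$ we have $J=\xi^\tau J^*$, where $J^*$ is holomorphic and
\begin{equation}\label{eq:edge}
J^*(0,\eta,s)=\sum_{j=j_0}^{j_1}c_j(s)\eta^j,\qquad j_0<j_1,\qquad c_{j_0}c_{j_1}\not\equiv0.
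\end{equation}
The analytic set $W_0=\{J^*=0\}\subset U_\nu\times S$ has pure dimension $2$, and none of its components lies in $\{\xi=0\}$. Since $\Sigma$ is closed, it follows that $\Phi(W_0)\subset\Sigma$.

\step{4} We apply Lemma \ref{lem:curve}. Let $\mathfrak n\colon W_1\to W_0$ be the normalization, and put $\psi=\Phi\circ\mathfrak n$. This map is injective outside the analytic set
\[
T=\mathfrak n^{-1}\bigl(\{\xi=0\}\cup(W_0)_{\rm sing}\bigr),
\]
which has dimension $1$. Let $S_0=\{c_{j_0}c_{j_1}\neq0\}\subset S$. By \eqref{eq:edge}, the projection of the curve $W_0\cap\{\xi=0\}$ to $S$ is finite and surjective over $S_0$. Hence $\mathfrak n^{-1}(\{\xi=0\})$ has a one-dimensional irreducible component $\Gamma_1$ whose projection $q\colon\Gamma_1\to S$ is finite and surjective over $S_0$. By \eqref{eq:beta},
\[
\psi=\beta\circ q\qquad\text{on }\Gamma_1.
\]

Remove from $W_1$ its singular points, which are isolated, the singular points of $T$, and all components of $T$ other than $\Gamma_1$. What remains of $\Gamma_1$ is a connected smooth curve $\Gamma$, and $\Gamma_1\setminus\Gamma$ is discrete. Let $W$ be the connected component of the remaining surface which contains $\Gamma$. Lemma \ref{lem:curve} applies to $\psi\colon W\to\Sigma$ and gives a set $\Theta$.

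Let $Z\subset S$ be the union of $S\setminus S_0$ and of the images under $q$ of $\Gamma_1\setminus\Gamma$, of $\Gamma\cap\Theta$, and of the critical points of $q|_\Gamma$. This set is countable, and it is closed because $q$ is proper over $S_0$. The curve $\Gamma^\circ=q^{-1}(S\setminus Z)$ is an open subset of $\Gamma\setminus\Theta$, and
\[
q\colon\Gamma^\circ\longrightarrow S\setminus Z
\]
is an unramified covering of some finite degree $d\geq1$.

\step{5} We conclude that $\beta$ is constant and that $S$ is planar. Suppose that $\beta$ is not constant. Then its fibers are countable. By Lemma \ref{lem:curve}(i), we can choose $s\in S$ whose orbit misses $Z$ and for which $\psi|_{\Gamma^\circ}$ has a finite fiber over $\beta(s)$. But $\beta\circ\gamma=\beta$, so this fiber contains the nonempty sets $q^{-1}(\gamma^ns)$ for all $n\in\Z$. This is a contradiction.

Hence $\beta$ is constant, and by Lemma \ref{lem:curve}(ii), $\Gamma^\circ$ is an open subset of a compact Riemann surface $R$. Suppose that $S$ is not planar. Then it contains simple closed curves $\alpha,\alpha'$ with $\alpha\cdot\alpha'=1$. For large $k$, the translates of $\alpha\cup\alpha'$ by the powers of $\gamma^k$ are pairwise disjoint. Replace the translated curves by nearby parallel curves $\alpha_i,\alpha_i'$ $(i\in\Z)$ which miss the countable set $Z$. Their preimages in $\Gamma^\circ$ are cycles with
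\[
q^{-1}(\alpha_i)\cdot q^{-1}(\alpha_j')=d\,\delta_{ij}.
\]
Thus $H_1(R,\Z)$ has infinite rank, which is absurd.
\end{proof}

Over affine algebraic curves, the answer depends only on the genus and on winding numbers.

\begin{corollary}\label{cor:affine}
Let $B$ be the complement of a nonempty finite set in a compact connected Riemann surface $\overline B$, and let $g\colon B\to\C^*$ be holomorphic and not null-homotopic. Then $g^*E_{\CL}$ is not Stein. It is an open subset of a Stein space precisely in the following two cases:
\begin{enumerate}[\rm(i)]
\item $\overline B$ has genus $0$, and $g$ has nonzero winding number at exactly two punctures;
\item $\overline B$ has genus $1$, and $g$ has winding number zero at every puncture.
\end{enumerate}
In particular, if $p\colon E_{\CL}\to\C^*$ is the projection, then the manifold
\[
\{(b,e)\in\C\times E_{\CL}\mid b^2=1+p(e)\}
\]
is a counterexample to the open immersion problem.
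\end{corollary}

\begin{proof}
Write $g^*E_{\CL}$ as a bundle $E(A,S)$, as in Section \ref{ss:bundles}. Suppose that $h$ is as in Proposition \ref{prop:stein}(d). Then $d\log h$ descends to $B$, and $\Delta\log h=-|\nabla\log h|^2$. For real $\theta\in C_c^\infty(B)$, integration by parts and the Cauchy--Schwarz inequality give
\[
\int_B\theta^2|\nabla\log h|^2\leq4\int_B|\nabla\theta|^2.
\]
Using logarithmic cut-offs at the punctures, we can let $\theta\to1$ while the right side tends to $0$. So $h$ is constant, which is impossible. Hence $g^*E_{\CL}$ is not Stein.

It remains to decide when $S$ is planar. In case (i), $S$ is an open subset of the universal covering of $\C^*$. In case (ii), it is an open subset of an infinite cyclic covering of $\overline B$, which is biholomorphic to $\C^*$.

Conversely, let $S$ be planar. As in Step 1 of the proof of Theorem \ref{thm:main}, we may take $S\subset\C$ with $\gamma$ affine. Since $\gamma$ has infinite order and acts freely and properly discontinuously on $S$, it is conjugate to $z\mapsto z+1$, or to $z\mapsto cz$ with $|c|\neq1$ and $0\notin S$. So $B$ embeds in $\C/\Z\subset\mathbb P^1$ or in $\C^*/c^\Z$, and $S$ is induced by the corresponding covering. The embedding extends to an isomorphism from $\overline B$ onto the compact surface in question, which gives (i) or (ii).

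The last manifold in the statement is the pull-back by $g(b)=b^2-1$ on $\C\setminus\{\pm1\}$. The winding numbers of this function are $1$, $1$ and $-2$.
\end{proof}

\vspace{10pt}

We turn to dimension two. Our surface is glued from planes in the manner of Danielewski surfaces \cite{Fieseler}, but with infinitely many charts. The use of an accumulating sequence of analytic discs is modelled on Forn\ae ss' examples \cite{F76,F78}. The discs are the graphs $w=z^j$. Such graphs, with unbounded winding numbers, were used by Ivashkovich \cite{Iv} to exhibit a function which extends along each of them without extending to a pinched domain. The new point is that increasingly deep gluings along these graphs preserve the separation of points but destroy all anticanonical sections.

\begin{theorem}\label{thm:surface}
For every $n\geq2$, there is a bounded, locally closed complex submanifold $M\subset\C^{n+1}$ of dimension $n$ which is diffeomorphic to $\R^{2n}$ and satisfies $H^0(M,K_M^{-1})=0$. This manifold admits no locally biholomorphic map to a Stein space. In particular, it is not biholomorphic to an open subset of a Stein space.
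\end{theorem}

\begin{proof}
Steps 1--5 treat the case $n=2$, and Step 6 completes the proof.

\step{1} We construct a surface $N$ with enough holomorphic functions. For each $j\geq2$, let $N_j$ be a copy of $\C^2$ with coordinates $(z,t_j)$. We glue the $N_j$ by identifying each open set $\{z\neq0\}\subset N_j$ with $\C^*\times\C$, with coordinates $(z,w)$, by the formula
\begin{equation}\label{eq:glue}
w=z^j+z^{j^2}t_j.
\end{equation}
The resulting space $N$ is the disjoint union of $\C^*\times\C$ and the lines $L_j=\{z=0\}\subset N_j$. The functions $z$ and $w$ are holomorphic on $N$. For positive integers $k_2,\dots,k_{j-1}$ depending on $j$, consider
\[
R_j=\Bigl(\frac w{z^j}\Bigr)^{j^2}\prod_{i=2}^{j-1}\Bigl(1-\frac w{z^i}\Bigr)^{k_i}
\qquad\text{and}\qquad t_jR_j=\frac{w-z^j}{z^{j^2}}\,R_j.
\]
We examine these two functions in each chart $N_l$.

If $l=j$, then $w/z^j=1+z^{j^2-j}t_j$, and $w/z^i$ is divisible by $z$ for $i<j$. Both functions are holomorphic on $N_j$, and $R_j=1$ on $L_j$.

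If $l>j$, the product over $i$ is holomorphic and $(w/z^j)^{j^2}$ is divisible by $z^{j^2}$, while $t_j$ has a pole of order $j^2-j$ along $L_l$. Both functions are holomorphic on $N_l$ and vanish on $L_l$.

If $l<j$, the factors with $i<l$ are holomorphic, and $1-w/z^l=-z^{l^2-l}t_l$ vanishes on $L_l$. The remaining factors, including $t_j$, have poles along $L_l$ of total order bounded in terms of $j$ and $k_{l+1},\dots,k_{j-1}$. We choose $k_{j-1},k_{j-2},\dots,k_2$, in this order, so large that both functions are holomorphic on $N_l$ and vanish on $L_l$ for every $l<j$.

The functions $z,w,R_j,t_jR_j$ are then holomorphic on $N$ and separate its points. In particular, $N$ is Hausdorff, so it is a complex manifold.

\step{2} We embed an open subset of $N$ in $\C^3$. Choose numbers $\varepsilon_j$ with $0<\varepsilon_{j+1}<\varepsilon_j/2$, so small that
\[
f=\sum_{j\geq2}\varepsilon_j(3+t_j)R_j
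\]
converges locally uniformly on $N$. On $L_j$ we have $f=\varepsilon_j(3+t_j)$. Put
\[
V=\{\tfrac14<|z|<\tfrac12,\ |w|<1\},\qquad V_j=\{|z|<\tfrac12,\ |t_j|<1\}\subset N_j,\qquad M_0=V\cup\bigcup_{j\geq2}V_j.
\]
We have $|w|<1$ on $\overline V_j$, so $M_0\cap\{|z|>\frac14\}=V$. The sets $V_j$ are pairwise disjoint, since for $2\leq i<j$ and $0<|z|<\frac12$,
\[
|z|^{i^2}+|z|^{j^2}\leq2|z|^{i+2}<\tfrac12|z|^i\leq|z^i-z^j|.
\]
Let $c=\max_{\overline V}|f|$. The maximum principle and the Schwarz lemma, applied in $z$ with $t_j$ fixed, give
\begin{equation}\label{eq:schwarz}
|f|\leq c,\qquad|f-\varepsilon_j(3+t_j)|\leq4c|z|\qquad\text{on }V_j.
\end{equation}

Thus $F=(z,w,f)\colon M_0\to\C^3$ is bounded. It is an immersion, because $(z,w)$ are coordinates where $z\neq0$ and $(z,f)$ are local coordinates along $L_j$. It is injective, because $f$ maps the sets $L_j\cap V_j$ bijectively onto the pairwise disjoint discs $\varepsilon_j(3+\DD)$.

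To see that $F$ is a homeomorphism onto its image, let $F(y_k)\to F(y)$ with $y_k,y\in M_0$. If $z(y)\neq0$, then clearly $y_k\to y$. If $y\in L_j$, then $z(y_k)\to0$, so $y_k\in V_{j_k}$ for some $j_k$ when $k$ is large. By \eqref{eq:schwarz},
\[
\varepsilon_{j_k}\bigl(3+t_{j_k}(y_k)\bigr)\longrightarrow\varepsilon_j\bigl(3+t_j(y)\bigr).
\]
The discs above are open and disjoint. Hence $j_k=j$ for large $k$, and $y_k\to y$. So $F(M_0)$ is a bounded, locally closed submanifold of $\C^3$.

\step{3} We prove that $H^0(M_0,K_{M_0}^{-1})=0$. Write a section as $g\,\partial_z\wedge\partial_w$ on $M_0\cap\{z\neq0\}$. By \eqref{eq:glue}, $\partial_z\wedge\partial_w=z^{-j^2}\partial_z\wedge\partial_{t_j}$. Hence $g=z^{j^2}g_j$ on $V_j\setminus L_j$, with $g_j\in\cO(V_j)$.

Suppose that the section is not zero. As $M_0$ is connected, on $V$ we have $g=w^mg^*$, with $m\geq0$, $g^*\in\cO(V)$ and $g^*(\cdot,0)\not\equiv0$. Choose a circle $|z|=r$, with $\frac14<r<\frac12$, on which $g^*(z,0)$ has no zeros. Let $d$ be the winding number of $g^*(z,0)$ on this circle. For large $j$, the function
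\[
g(z,z^j)=z^{mj}g^*(z,z^j)
\]
has no zeros on the circle, and its winding number is $mj+d$. On the other hand, it equals $z^{j^2}g_j(z,0)$, which is holomorphic on $|z|<\frac12$. The argument principle gives $mj+d\geq j^2$ for all large $j$, a contradiction.

\step{4} We remove real surfaces from $M_0$ without creating new sections. Fix a smooth function $\kappa\colon\DD\to[0,\frac18]$ with compact support and $\kappa\not\equiv0$. Put
\[
\Lambda_j=\{z=\kappa(t_j)\}\subset V_j,\qquad M=M_0\setminus\bigcup_{j\geq3}\Lambda_j.
\]
The $\Lambda_j$ lie in $M_0\cap\{|z|\leq\frac18\}$, a closed subset of $M_0$ covered by the disjoint open sets $V_j$. So $M$ is open in $M_0$.

We claim that every $g\in\cO(V_j\setminus\Lambda_j)$ extends holomorphically to $V_j$. Write $t=t_j$, and choose $r<1$ with $\operatorname{supp}\kappa\subset\{|t|<r\}$. The integral
\[
\frac1{2\pi i}\int_{|\tau|=r}\frac{g(z,\tau)}{\tau-t}\,d\tau
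\]
is holomorphic for $0<|z|<\frac12$ and $|t|<r$. It equals $g(z,t)$ when $z\notin[0,\frac18]$, and hence, by continuity, wherever both are defined. Thus $g$ extends to $V_j\setminus L_j$. Its Laurent coefficients in $z$ of negative index are holomorphic functions of $t\in\DD$. They vanish on the nonempty open set $\{\kappa\neq0\}$, so they vanish identically. This proves the claim.

Since $K^{-1}_{M_0}$ is trivial on each $V_j$, every section over $M$ extends to $M_0$. By Step 3, $H^0(M,K_M^{-1})=0$.

\step{5} We prove that $M$ is diffeomorphic to $\R^4$. Let $\vartheta(z)$ be a smooth function with compact support in $\{|z|<\frac14\}$ which equals $1$ on $\{|z|\leq\frac18\}$. The time-one map of the vector field $\kappa(t_j)\vartheta(z)\,\partial/\partial\operatorname{Re}z$ on $V_j$ takes $L_j\cap V_j$ to $\Lambda_j$. The supports of these fields form a locally finite disjoint family in $M_0$. Hence $M$ is diffeomorphic to
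\[
M_1=V\cup V_2\cup\bigcup_{j\geq3}(V_j\setminus L_j).
\]

Let $Q\subset M_1$ be compact. The set $Q\cap\{|z|\leq\frac14\}$ is a finite union of compact sets $Q_j\subset V_j$. For each $j\geq3$ which occurs, take the real vector field on $V_j\setminus L_j$ which dilates $z$ and fixes $t_j$, and multiply it by a suitable nonnegative function with compact support. Its flow moves $Q_j$ into $\{|z|>\frac14\}$ and never decreases $|z|$. So a diffeomorphism of $M_1$ takes $Q$ into $V\cup V_2$.

In the coordinates $(z,t_2)$, each nonempty slice $\{z=\text{const}\}$ of $V\cup V_2$ is a disc containing $t_2=0$. The flow $t_2\mapsto e^{-s}t_2$, again cut off, therefore moves any compact subset of $V\cup V_2$ into $V_2$. It follows that $Q$ lies in an open subset of $M_1$ diffeomorphic to the bidisc $V_2$, and so to $\R^4$. By (F5), $M_1$ is diffeomorphic to $\R^4$.

\step{6} We pass to arbitrary dimension and exclude maps to Stein spaces. The product $M'=F(M)\times\DD^{n-2}\subset\C^{n+1}$ is a bounded, locally closed submanifold diffeomorphic to $\R^{2n}$. A section of $K_{M'}^{-1}$ restricts on each slice $F(M)\times\{y\}$ to a section of $K_M^{-1}$, so it vanishes.

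Suppose that $\alpha\colon M'\to X$ is a locally biholomorphic map to a Stein space. The coherent sheaf $\mathcal Hom(\Omega^n_X,\cO_X)$ restricts to the anticanonical bundle on the open submanifold $\alpha(M')$. By Cartan's theorem A, it has a global section which does not vanish at a given point of $\alpha(M')$. This section pulls back to a nonzero section of $K_{M'}^{-1}$, a contradiction.
\end{proof}

\vspace{10pt}

We conclude by comparing the two counterexamples.

\begin{remark}
In view of Theorem \ref{thm:surface}, one might hope to rescue the open immersion problem by also requiring that global vector fields generate the tangent bundle, as they do on every smooth open subset of a Stein space. Theorem \ref{thm:main} shows that this is not enough, because every $E(A,S)$ is holomorphically parallelizable. Indeed, the vector fields $\sum_i(e_\pm)_i\,u_i\,\partial/\partial u_i$ on $D$ are multiplied by $\lambda^{\pm1}$ under $\phi_*$. They span line bundles on $E$ which are pulled back from $B$, and are therefore trivial. Together with $\partial/\partial\zeta$, they give a global frame.

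Our results do not decide whether the particular threefold proposed by Kusakabe and Ohsawa \cite{KO}, the punctured anticanonical bundle of Forn\ae ss' ramified surface, is open in a Stein space.
\end{remark}

\begin{thebibliography}{99}

\bibitem{CL} G. C\oe ur\'e, J.-J. Loeb, \emph{A counterexample to the Serre problem with a bounded domain of $\C^2$ as fiber}, Ann. of Math. (2) \textbf{122} (1985), 329--334.

\bibitem{CJ} M. Col\c toiu, C. Joi\c ta, \emph{On the open immersion problem}, Math. Ann. \textbf{356} (2013), 1203--1211.

\bibitem{Fieseler} K.-H. Fieseler, \emph{On complex affine surfaces with $\C^+$-action}, Comment. Math. Helv. \textbf{69} (1994), 5--27.

\bibitem{Fischer} G. Fischer, \emph{Complex Analytic Geometry}, Lecture Notes in Math. 538, Springer, 1976.

\bibitem{F76} J. E. Forn\ae ss, \emph{An increasing sequence of Stein manifolds whose limit is not Stein}, Math. Ann. \textbf{223} (1976), 275--277.

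\bibitem{F78} J. E. Forn\ae ss, \emph{A counterexample for the Levi problem for branched Riemann domains over $\C^n$}, Math. Ann. \textbf{234} (1978), 275--277.

\bibitem{GN} R. C. Gunning, R. Narasimhan, \emph{Immersion of open Riemann surfaces}, Math. Ann. \textbf{174} (1967), 103--108.

\bibitem{Hirz} F. Hirzebruch, \emph{Hilbert modular surfaces}, Enseign. Math. (2) \textbf{19} (1973), 183--281.

\bibitem{Iv} S. Ivashkovich, \emph{Banach analytic sets and a non-linear version of the Levi extension theorem}, arXiv:1203.1433.

\bibitem{KM} J. Koll\'ar, S. Mori, \emph{Birational Geometry of Algebraic Varieties}, Cambridge Univ. Press, 1998.

\bibitem{KO} Y. Kusakabe, T. Ohsawa, \emph{Holomorphic interpolation and the Levi problem}, arXiv:2611.10807.

\bibitem{Maskit} B. Maskit, \emph{The conformal group of a plane domain}, Amer. J. Math. \textbf{90} (1968), 718--722.

\bibitem{Milnor} J. Milnor, \emph{Differential topology}, in: Lectures on Modern Mathematics, Vol. II, Wiley, 1964, 165--183.

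\bibitem{Nar} R. Narasimhan, \emph{Imbedding of holomorphically complete complex spaces}, Amer. J. Math. \textbf{82} (1960), 917--934.

\bibitem{OZ} K. Oeljeklaus, D. Zaffran, \emph{Steinness of bundles with fiber a Reinhardt bounded domain}, Bull. Soc. Math. France \textbf{134} (2006), 451--473.

\bibitem{Preda} O. Preda, \emph{The C\oe ur\'e--Loeb example as an open subset of a Stein space}, arXiv:2608.25885.

\bibitem{Stein} K. Stein, \emph{\"Uberlagerungen holomorph-vollst\"andiger komplexer R\"aume}, Arch. Math. \textbf{7} (1956), 354--361.

\bibitem{Z01} D. Zaffran, \emph{Serre problem and Inoue--Hirzebruch surfaces}, Math. Ann. \textbf{319} (2001), 395--420.

\bibitem{Z08} D. Zaffran, \emph{Holomorphic functions on bundles over annuli}, Math. Ann. \textbf{341} (2008), 717--733.

\end{thebibliography}

\end{document}
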